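\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\RE}{\mathbb R}
\newcommand{\CO}{\mathbb C}
\newcommand{\ve}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\KK}{\mathcal K}
\newcommand{\II}{\mathcal I}
\newcommand{\dd}{\mathfrak d}
\newcommand{\WH}{\widehat H}
\newcommand{\wto}{\rightharpoonup}

\title[Scale invariant effective Hamiltonians for many particles]{Scale Invariant Effective Hamiltonians for Many Particles with Resonant Short-Range Interactions}
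\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ particles, with arbitrary masses, spins and statistics, on a metric graph with a compact core of size $\ve$, or in $\RE^d$. The potentials have range $\ve$ and strength $\ve^{-2}$, and clusters of any size may have resonances or bound states at zero energy. We assume that the negative spectrum is finite, which rules out the Efimov effect.

We prove that, except possibly in one explicitly described case, the Hamiltonian converges as $\ve\to0$, in a generalized norm resolvent sense, to a scale invariant zero-range Hamiltonian. The limit acts on the particles and on finitely many species of molecules, and it is determined by finitely many orthogonal projections for each cluster. The exception requires a degenerate resonance of at least four bodies and, inside that cluster, a subsystem with a borderline scaling exponent. For an exceptional cluster we still prove that all limit points are scale invariant.
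\end{abstract}

\maketitle

\begin{footnotesize}
\emph{Keywords:} Metric graphs; $N$-body Schr\"odinger operators; zero-energy resonances; point interactions.

\emph{MSC 2020:} 81Q35; 81V70; 47A10.
\end{footnotesize}

\section{Introduction}
Cacciapuoti \cite{C} showed that, for one quantum particle, a small compact core of a metric graph can be replaced by a single vertex. The vertex conditions are scale invariant and depend only on the zero-energy solutions of the core. The same mechanism produces point interactions from potentials $\ve^{-2}V(x/\ve)$ on the line \cite{GoH} and in $\RE^3$ \cite{AGHH}.

We ask whether this principle survives when there are many interacting particles. Every group of particles can now be resonant, near the core or far from it, and the resonances of small groups change the problem seen by larger ones. The physical theory of resonant few-body systems and of the unitary gas takes a scale invariant zero-range model as its starting point \cite{WC,NS}. Such a model is not always available: three resonant bosons in $\RE^3$ have infinitely many bound states (the Efimov effect, see \cite{Sob}). One expects the accumulation of negative spectrum at zero to be the only obstruction. Our aim is to prove this for any number of particles, and we do so up to one exceptional case.

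The assumptions, made precise in Section \ref{s:2}, are the following.
\begin{itemize}
\item[(i)] The particles move on a graph with a core of size $\ve$ and infinite leads, or in $\RE^d$. They may be bosons, fermions, or distinguishable.
\item[(ii)] The potentials may involve any number of particles. They have the form $\ve^{-2}V(\cdot/\ve)$, with $V$ bounded, of finite range and of arbitrary sign.
\item[(iii)] (Stability) The negative spectrum consists of finitely many eigenvalues.
\end{itemize}

The effective Hamiltonian is built cluster by cluster. The limits of the proper subsystems define an auxiliary operator $\Lambda\ge0$ on the unit sphere of the configuration space, with eigenvalues $\nu^2$. In a suitable normalization, a decaying zero-energy solution behaves like $r^{-\nu}$, unless it decays faster than any power. If $0<\nu<1$ it is a \emph{resonance}, and it changes the boundary condition at the point where the whole cluster collides. Faster decaying solutions survive in the limit as new point particles, which we call \emph{molecules}. For one particle on a graph one has $\Lambda=1/4$, and these two effects are those found in \cite{C}.

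We call a system \emph{marginal} if $\Lambda$ has the eigenvalue zero, or if there is a zero-energy solution with $\nu=1$. When no subsystem is marginal we obtain convergence at a power rate. Marginal subsystems are allowed too, and the limit exists unless one of them lies inside a cluster whose resonances fill only part of a degenerate eigenspace of $\Lambda$. For such an \emph{exceptional} cluster we prove that all limit points are scale invariant and have the same spectrum in a harmonic trap. We do not prove that they coincide, and we obtain no general result for systems that strictly contain an exceptional cluster. We know of no stable system for which convergence fails.

The proof is an induction on the number of bodies, and uses no explicit resolvent formula. Away from the total collision the system is locally a product of smaller ones. This gives a three-shell inequality, from which we deduce that the non-growing zero-energy solutions form a finite dimensional space. Near the total collision, every low-energy state is one of these solutions plus a small remainder. The three-shell argument is borrowed from the theory of tangent cones \cite{Sim}, the weighted spaces from elliptic theory on cylinders \cite{LM}, and the notion of convergence from the quasi unitary equivalence of Exner and Post, see \cite{Post}.

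The one-particle theory of shrinking edges is developed further in \cite{BLS,Bor,BBKR}. Singular two-particle interactions on graphs are constructed in \cite{BK}. Many-body contact Hamiltonians have been derived from short-range potentials in dimension one \cite{BCFT,GHL} and two \cite{GH}, with scalings different from ours. In dimension three they have been constructed directly for certain fermionic systems, see, e.g., \cite{CDFMT,MS}.

By scaling, our problem concerns the resolvent of a fixed $N$-body operator at the threshold of total break-up. The closest results are those of Skibsted and Wang \cite{SW}, on two-cluster thresholds; of Barth, Bitter and Vugalter \cite{BBV}, on virtual levels when no subsystem is resonant; and of Gridnev \cite{Gri}, on the finiteness of the discrete spectrum with certain critical subsystems. We are not aware of an earlier identification of the limit for arbitrary $N$ with resonant subsystems of arbitrary size. The radial form of our effective Hamiltonians, and the ladders of trapped levels, were found within the zero-range model by Werner and Castin \cite{WC}.

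Section \ref{s:2} contains the definitions and the main results, Th.s \ref{t:main} and \ref{t:step}. Section \ref{s:3} develops the localization tools. In Section \ref{s:4} we separate variables, and in Section \ref{s:5} we study the zero-energy solutions. The results are proved in Section \ref{s:6}. A commutator estimate is left to Appendix \ref{a:A}.

\subsection*{Index of notation}
\begin{itemize}
\item $H^\ve$ full Hamiltonian; $\Lambda$ auxiliary Hamiltonian; $H_P$ effective Hamiltonian.
\item $L$ limiting operator away from the total collision.
\item $\NN$ non-growing zero-energy solutions; $Z\subset\NN$ molecules.
\item $J$ identification map; $\eta$ error of the approximation.
\end{itemize}

\section{Preliminaries and main result}\label{s:2}

\subsection{Full Hamiltonian}
Let $M$ be either $\RE^d$, or a metric graph made of a compact core and finitely many half-lines (\emph{leads}). In the second case we set $d=1$, and $\pi:M\to M_0$ collapses the core to the vertex $0$ of the star-graph $M_0$. In the first case $M_0=\RE^d$ and $\pi$ is the identity.

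Particle $i$ has a mass $m_i>0$, a finite dimensional spin space, and a Hamiltonian $h_i=-m_i^{-1}\Delta+B_i$, with arbitrary self-adjoint vertex conditions. The potential $B_i$ is supported in the core (in a compact set if $M=\RE^d$). For each set $Q$ of at least two particles we are given:
\begin{itemize}
\item a compactly supported potential $W_Q$ on $M^Q$;
\item a translation invariant potential $V_Q$ on $(\RE^d)^Q$, which vanishes on configurations of diameter larger than one. On a graph it acts when all the particles of $Q$ are on the same lead.
\end{itemize}
All potentials are bounded and take values in the Hermitian matrices on the spins involved. The particles are divided into bosonic and fermionic species, and the data are invariant under permutations within each species. Wave functions always have the corresponding symmetry.

A \emph{system} $S$ is a set $I$ of particles, considered in one of two ways:
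\begin{align*}
&\text{\emph{pinned}:}&&X=M^I,\quad X^0=M_0^I,&&H=\sum_{i\in I}h_i+\sum_{Q\subset I}(V_Q+W_Q);\\
&\text{\emph{free} ($|I|\ge2$):}&&X=X^0=\Big\{x\in(\RE^d)^I\,\Big|\,\sum m_ix_i=0\Big\},&&H=-\Delta_X+\sum_{Q\subset I}V_Q .
\end{align*}
We use the metric $\sum m_i\,dx_i^2$, and denote the Hilbert space by $\HH$. The \emph{subsystems} of $S$ are the free systems formed by subsets of $I$ and, if $S$ is pinned, also the pinned ones. In a pinned system we count the core (or the origin) as an additional \emph{body}, placed at $x_0=0$. Thus proper subsystems have fewer bodies.

We call $S$ \emph{stable} if the negative spectral subspace of $H$ is finite dimensional. Every proper subsystem is then non-negative. Otherwise, by moving a negative energy trial state and the remaining bodies far apart, we would get infinitely many negative energy states with disjoint supports.

Set
\[
H^\ve:=\ve^{-2}H,\qquad R:=\dist(\pi x,0),\qquad r:=\ve R .
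\]
Up to a dilation, $H^\ve$ is the Hamiltonian with a core of size $\ve$ and potentials $\ve^{-2}V(\cdot/\ve)$, as in \cite{C}. We keep $\HH$ fixed and regard $\ve\pi x\in X^0$ as the position: a function $\theta$ on $X^0$ acts on $\HH$ as $\theta(\ve\pi x)$, and supports are understood accordingly. On $X^0$ itself, $r$ is the distance from $0$. We write $\|\cdot\|_O$ for the $L^2$-norm on a region $O$. Positive constants $C,c,p,\delta$ do not depend on $\ve$ and may change from line to line.

\subsection{Zero-energy solutions}
Let $D_{loc}(H)$ consist of the functions which are locally in the form domain and satisfy $Hu\in L^2_{loc}$ in the weak sense. Set $A_0:=\{R<e\}$, $A_k:=\{e^k\le R<e^{k+1}\}$ for $k\ge1$, and
\[
\ord u:=\limsup_{k\to\infty}k^{-1}\log\|u\|_{A_k}-1 .
\]
\begin{Definition}
Let $\NN_s$ be the space of solutions $\varphi\in D_{loc}(H)$ of $H\varphi=0$ with $\ord\varphi\le s$. We set $\NN:=\NN_0$ and $Z:=\NN_{-1}$. For $0\le\nu<1$ we fix a complement $E_\nu$ of $\bigcup_{s<-\nu}\NN_s$ in $\NN_{-\nu}$, and set $n_\nu:=\dim E_\nu$.
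\end{Definition}
If $\dim Z<\infty$ we fix a scalar product in $Z$, namely that of $\HH$ when $Z\subset\HH$. For small $\ve$ the map $\varphi\mapsto\mathbf 1_{\{r<1\}}\varphi$ is injective on $Z$. We denote by $\iota^\ve:Z\to\HH$ the isometry in its polar decomposition. For a single particle $Z$ is the spin space, and for the core alone $Z=\CO$. The same choices are made for subsystems which differ by a permutation of identical particles.

\subsection{The identification map}
Let $b$ be a partition of the bodies into clusters, so that each cluster is a subsystem or a single body. Let $X_b\subset X^0$ be the set where the bodies of each cluster coincide. Its \emph{open stratum} is the part where different clusters have different positions. Let $Z_b$ and $\iota_b^\ve$ be the tensor products of the spaces $Z$ and of the maps $\iota^\ve$ of the clusters. We define $\HH^0$ as the subspace of
\[
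\bigoplus_bL^2(X_b;Z_b)
\]
with the prescribed permutation symmetry. For the partition with one cluster $X_b$ is a point. Hence $\HH^0=\HH^{out}\oplus Z$, where $\HH^{out}$ involves only proper subsystems.

Write $x=(x_b,x^b)$. Here $x_b\in X_b$ gives the centers of mass of the free clusters, and $x^b$ gives their relative coordinates and the positions of the pinned particles. Set
\[
(\widehat J_bw_b)(x):=\ve^{\dim X_b/2}\big[\iota_b^\ve w_b(\ve x_b)\big](x^b).
\]
On a graph this is taken to be zero unless each free cluster lies on a single lead. Each $\widehat J_b$ is a contraction. Given $\sigma=\sigma(\ve)\to0$ with $\sigma\ge\ve^{1/2}$, let $\Omega_b$ be the set where $\ve\dist(\pi x_i,\pi x_j)\le\sigma$ holds exactly for the pairs of bodies in the same cluster of $b$. These sets are disjoint, so that
\[
J=J^\ve:\HH^0\to\HH,\qquad Jw:=\sum_b\mathbf 1_{\Omega_b}\widehat J_bw_b ,
\]
is a contraction.

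For a self-adjoint operator $H^0$ in $\HH^0$ we set $\dd(u,w):=(H^\ve u,Jw)-(u,JH^0w)$, and we denote by $\|\cdot\|_1$ the graph norms of $H^\ve$ and of $H^0$. Let $\eta(H^\ve,H^0)$ be the least $\eta$ such that
\begin{equation}\label{eta}
|\dd(u,w)|\le\eta\|u\|_1\|w\|_1,\qquad\|(1-JJ^*)u\|\le\eta\|u\|_1,\qquad\|(1-J^*J)w\|\le\eta\|w\|_1
\end{equation}
for all $u\in D(H^\ve)$ and $w\in D(H^0)$. The first two bounds give, for $z\in\CO\backslash\RE$,
\begin{equation}\label{res}
\|(H^\ve-z)^{-1}-J(H^0-z)^{-1}J^*\|\le C_z\,\eta(H^\ve,H^0).
\end{equation}

\subsection{Auxiliary Hamiltonian}
The next definitions are recursive. Assume that every proper subsystem $S'$ has an effective Hamiltonian $H^0_{S'}$, in the sense of Def. \ref{d:eff} below. For two bodies this assumption is empty.

A point $y\in X^0\backslash\{0\}$ lies in the open stratum of a unique partition $a$. A \emph{chart} at $y$ is a small conic neighborhood of $y$, invariant under the permutations fixing $y$. We require that in the chart different clusters of $a$ are at distance at least $cr$ from each other, and that the same holds for the chart and its other permuted copies. Functions with the prescribed symmetry on the union of these copies are identified with functions on the chart. Over the chart, $\HH^{out}$ then coincides with $L^2(\RE^{\dim X_a})\otimes\bigotimes_{S'\in a}\HH^0_{S'}$, where we have the operator
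\[
H_a^0:=-\Delta_{x_a}+\sum_{S'\in a}H^0_{S'} .
\]
Let $\DD_c$ be the span of the elements of the domains $D(H_a^0)$ which have compact support in a chart. For $w\in\DD_c$, let $Lw$ be obtained by applying $-\Delta$ to each $w_b$ on its open stratum. This agrees with the action of $H_a^0$, see Section \ref{s:3}. We write $\HH^{out}_{loc}$ for the functions which are square integrable on compact subsets of $X^0\backslash\{0\}$. Let $\DD$ consist of the $w\in\HH^{out}_{loc}$ for which there is $g=:Lw\in\HH^{out}_{loc}$ with $(w,Lw')=(g,w')$ for all $w'\in\DD_c$.

Multiplying $w_b$ by $r^{\dim X_b/2-1}$ and using polar coordinates, we identify
\[
\HH^{out}=L^2((0,\infty),r\,dr)\otimes\KK .
\]
Dilations act as $(U_\lambda w)(r)=\lambda w(\lambda r)$ on $\HH^{out}$, and trivially on $Z$.

\begin{Definition}[Auxiliary Hamiltonian]
The operator $\Lambda$ in $\KK$ is defined by
\[
D(\Lambda):=\{Y\in\KK\,|\,1\otimes Y\in\DD\},\qquad L(1\otimes Y)=r^{-2}\otimes\Lambda Y .
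\]
\end{Definition}
By Prop. \ref{p:sep}, if $S$ is stable then $\Lambda$ is self-adjoint, non-negative, and has compact resolvent. We set $\KK_\nu:=\Ker(\Lambda-\nu^2)$, and call $\Sigma:=\{\nu\ge0\,|\,\KK_\nu\ne0\}$ the set of \emph{exponents}.

\subsection{Effective Hamiltonians}
Let $\tau_\nu:=-\partial_r^2-r^{-1}\partial_r+\nu^2r^{-2}$, acting in $L^2(r\,dr)\otimes\KK_\nu$. For $\nu\ge1$ it is essentially self-adjoint on $C_c^\infty(0,\infty)$. For $0<\nu<1$, the elements of the maximal domain behave as $r^{-\nu}w^-+r^\nu w^++o(r^\nu)$ at zero, with $w^\pm\in\KK_\nu$.

\begin{Definition}[Effective Hamiltonian]\label{d:eff}
Let $P=(P_\nu)$ be a family of orthogonal projections in $\KK_\nu$, $\nu\in\Sigma\cap(0,1)$. We denote by $H_P$ the operator $(\bigoplus_\nu\tau_\nu)\oplus0$ in $\HH^{out}\oplus Z$, with the boundary conditions
\begin{equation}\label{bc}
P_\nu^\perp w^-=0,\qquad P_\nu w^+=0\qquad(0<\nu<1),
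\end{equation}
and with the Friedrichs extension for the other $\nu$.

We say that $S$ \emph{has the effective Hamiltonian} $H_P$ if its proper subsystems have effective Hamiltonians, $\dim\NN<\infty$, and there is $\sigma_0(\ve)\to0$ such that $\eta(H^\ve,H_P)\to0$ whenever $\sigma_0\le\sigma\to0$.
\end{Definition}
Each $H_P$ is self-adjoint, non-negative and scale invariant: $H_PU_\lambda=\lambda^2U_\lambda H_P$.

\begin{Definition}[Marginal/Exceptional Case]
Let $S$ be stable, and let its proper subsystems have effective Hamiltonians.
\begin{itemize}
\item[(1)] $S$ is \emph{marginal} if $0\in\Sigma$, or if some $\varphi\in\NN$ has order exactly $-1$.
\item[(2)] $S$ is \emph{exceptional} if it has a marginal proper subsystem and, in addition, $0<n_\nu<\dim\KK_\nu$ for some $\nu\in(0,1)$.
\end{itemize}
\end{Definition}

\subsection{Main result}
\begin{Theorem}\label{t:main}
Let $S$ be a stable system, with any number of particles. If no subsystem of $S$ (including $S$) is exceptional, then $S$ has a scale invariant effective Hamiltonian $H_P$. In particular $\dim\NN<\infty$, and
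\[
\lim_{\ve\to0}\|(H^\ve-z)^{-1}-J(H_P-z)^{-1}J^*\|=0,\qquad z\in\CO\backslash\RE .
\]
If no subsystem is marginal, this norm is $O(\ve^\delta)$ for $\sigma=\ve^{1/2}$ and some $\delta>0$.
\end{Theorem}
This follows, by Eq. \eqref{res} and induction on the number of bodies, from the next theorem.

\begin{Theorem}\label{t:step}
Let $S$ be stable, and let its proper subsystems have effective Hamiltonians. Then $\dim\NN<\infty$, and every $\varphi\in\NN$ has order $-\infty$ or $-\nu$ with $\nu\in\Sigma$. Moreover:
\begin{itemize}
\item[(i)] There is $\sigma_0(\ve)\to0$ such that, if $\sigma_0\le\sigma\to0$, every sequence $\ve\to0$ has a subsequence along which $\eta(H^\ve,H_P)\to0$, for some $P$ with $\operatorname{rank}P_\nu=n_\nu$.
\item[(ii)] If $S$ is not exceptional, then $P$ does not depend on the sequence or on $\sigma$. Hence $S$ has an effective Hamiltonian.
\item[(iii)] If no subsystem of $S$ is marginal and $\sigma=\ve^{1/2}$, then $\eta(H^\ve,H_P)\le C\ve^\delta$.
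\end{itemize}
\end{Theorem}

\begin{Corollary}\label{c:cases}
A stable system has an effective Hamiltonian in each of the following cases.
\begin{itemize}
\item[(i)] $d=2$ or $d\ge4$. Here $H_P$ is the free Laplacian on each $X_b$.
\item[(ii)] No subsystem of four or more bodies has a zero-energy solution of order in $(-1,0)$. Resonances of two and three bodies, and molecules of any size, are unrestricted.
\item[(iii)] $M$ is a graph, and all the operators $h_i$, $V_Q$, $W_Q$ are non-negative.
\end{itemize}
In particular, Th. \ref{t:step} applies to every stable system of at most four bodies.
\end{Corollary}

The following consequence does not involve $J$, and holds for exceptional systems as well.

\begin{Corollary}\label{c:trap}
In the setting of Th. \ref{t:step} assume $H\ge0$. Let $E_j(\omega)$ be the $j$-th eigenvalue of $H+\omega^2R^2$. Then $E_j(\omega)/\omega$ converges as $\omega\to0^+$. Counted with multiplicity, the limits are: zero, $\dim Z$ times; the ladder $2(1-\nu)+4l$, $l=0,1,\dots$, repeated $n_\nu$ times for each $\nu\in\Sigma\cap(0,1)$; and the ladder $2(1+\nu)+4l$, once for each remaining dimension of $\KK_\nu$, $\nu\in\Sigma$.
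\end{Corollary}

\begin{Remark}
Stability cannot be dropped. If the negative spectrum of $H$ accumulates at zero, then $-1$ is in the spectrum of $H^\ve$ for a sequence $\ve\to0$. By Eq. \eqref{res}, there is then no non-negative limit.
\end{Remark}

\begin{Remark}
For one particle on a graph $\Sigma=\{1/2\}$, and $w^-$, $w^+$ are the values and the derivatives at the vertex. The projection $P_{1/2}$ is the projection $\widehat P$ of \cite{C}, and $Z$ consists of the zero modes supported in the core.

For two spinless bosons on a star-graph with $n\ge3$ leads, Kirchhoff conditions, and a pair potential $0\ne V\ge0$, the pair becomes impenetrable in the limit. Then $\Lambda$ is the Laplacian on the complete graph with $n$ vertices and edges of length $\pi/2$, with a Dirichlet pendant of length $\pi/4$ at each vertex. The exponents below $2$ solve $\cos(\pi\nu/2)=1-2/n$ or $\cos(\pi\nu/2)=-2/n$. Only the first lies in $(0,1)$, and it is simple. So, whatever the stable interaction $W$ near the junction, the limit on $\HH^{out}$ is one of two operators.
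\end{Remark}

\section{Localization}\label{s:3}
From now on $S$ is as in Th. \ref{t:step}. We take $\sigma$ such that
\[
\eta_*:=\sum_{S'\text{ proper}}\eta(H_{S'}^\ve,H_{S'}^0)\to0 .
\]
Until we know that $\dim Z<\infty$, only the restriction of $J$ to $\HH^{out}$ is used. By construction $J$ and $J^*$ move supports by at most $C\sigma$, and $\|\theta J-J\theta\|\le C_\theta\sigma$ for symmetric Lipschitz functions $\theta$. Since the $\widehat J_b$ are contractions and the $\Omega_b$ are disjoint, we also have
\begin{equation}\label{hat}
\Big\|Jw-\sum_b\widehat J_bw_b\Big\|^2\le C\big(\|w\|^2-\|Jw\|^2\big).
\end{equation}

A real, permutation invariant, continuous function $\theta$ on $X^0$ is \emph{admissible} if:
\begin{itemize}
\item it is smooth and bounded with all its derivatives (for a graph, on each product of closed leads);
\item the vectors $\xi_i:=m_i^{-1}\nabla_i\theta$ satisfy $\xi_i=\xi_j$ whenever $x_i=x_j$.
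\end{itemize}
For pinned systems we include the core, with $\xi_0=0$. For free systems, functions are extended to $(\RE^d)^I$ by translation invariance.

Smooth compactly supported functions of $r^2$ are admissible. So are symmetrized smooth functions of $\dist(x,y)^2$ with small support, and those of $\dist(x/r,y)^2$, with $y$ on the unit sphere, after a cut-off near $r=0$. Hence there are admissible partitions of unity subordinate to the charts. We fix a smooth $\chi(r)\in[0,1]$, equal to one for $r\le1/2$ and to zero for $r\ge1$, and set $\chi_\rho:=\chi(r/\rho)$.

\begin{Lemma}\label{l:comm}
Let $\theta$ be admissible, and let $O$ be a $c$-neighborhood of $\supp\nabla\theta$. Then $\theta$ preserves $D_{loc}(H)$ and, for $\ve\le1$,
\[
\|[H^\ve,\theta]u\|\le C\|u\|_O^{1/2}\big(\|u\|_O+\|H^\ve u\|_O\big)^{1/2}.
\]
\end{Lemma}
The proof is in App. \ref{a:A}. Replacing $\ve$ by $\ve/\rho$ we get, for $\ve\le\rho\le1$,
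\begin{equation}\label{commrho}
\|[H^\ve,\theta(\cdot/\rho)]u\|\le C\big(\rho^{-2}\|u\|_{\rho O}+\|H^\ve u\|_{\rho O}\big).
\end{equation}

In a chart, and for $r\ge C\sigma$, the operator $H^\ve$ coincides with $H_a^\ve:=-\ve^{-2}\Delta_{x_a}+\sum_{S'\in a}H_{S'}^\ve$. There $J$ coincides with the tensor product $J_a$ of the maps $J_{S'}$ and of the unitary dilation in $x_a$. The summands of $H_a^\ve$ commute and are non-negative, so each is bounded by the sum; the same holds for $H_a^0$. Applying Eq. \eqref{eta} in one factor at a time, we obtain
\begin{equation}\label{prod}
\eta(H_a^\ve,H_a^0)\le C\eta_* .
\end{equation}
By Prop. \ref{p:sep}-(iii) for the proper subsystems, $H_a^0$ acts as $-\Delta$ on the open strata, which have full measure. In particular it is local. By the same statement it is \emph{locally compact}: $\theta(H_a^0+1)^{-1}$ is compact if $\theta$ is bounded and has compact support. Indeed, this is equivalent to the compactness of $\theta e^{-H_a^0}$, which passes to tensor products. Eq. \eqref{prod} has two consequences.
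\begin{itemize}
\item[(R)] For $w\in D(H_a^0)$, the vector $u^\ve:=(H_a^\ve+1)^{-1}J_a(H_a^0+1)w$ satisfies
\[
\|u^\ve-J_aw\|+\|H_a^\ve u^\ve-J_aH_a^0w\|\le C\eta_*\|w\|_1 .
\]
\item[(W)] If $u^\ve$ is bounded in $D(H_a^\ve)$ and $J_a^*u^\ve\wto w$, then $w\in D(H_a^0)$ and $J_a^*H_a^\ve u^\ve\wto H_a^0w$. Moreover $J_a^*u^\ve\to w$ in norm on bounded sets.
\end{itemize}
For (W), note that $J_a^*u^\ve=(H_a^0+1)^{-1}J_a^*(H_a^\ve+1)u^\ve+o(1)$.

A \emph{test cut-off} is an admissible function with compact support in $X^0\backslash\{0\}$.

\begin{Lemma}\label{l:D}
\begin{itemize}
\item[(i)] For $w\in\DD_c$ there are $w^\ve\in D(H^\ve)$, supported in a fixed compact subset of $X^0\backslash\{0\}$, with $\|w^\ve-Jw\|+\|H^\ve w^\ve-JLw\|\le C_w\eta_*$.
\item[(ii)] Admissible functions preserve $\DD_c$. An element of $\DD_c$ supported in a chart belongs to the corresponding $D(H_a^0)$. The operator $L$ is symmetric on $\DD_c$.
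\item[(iii)] $w\in\DD$ if and only if $\theta w\in\DD_c$ for all test cut-offs $\theta$.
\end{itemize}
\end{Lemma}
\begin{proof}
(i) We may assume that $w\in D(H_a^0)$ is supported in a chart. Take $w^\ve=\theta u^\ve$, with $u^\ve$ as in (R) and $\theta=1$ near $\supp w$. Near $\supp\nabla\theta$ both $u^\ve$ and $H_a^\ve u^\ve$ are $O(\eta_*)$, so Lemma \ref{l:comm} controls the commutator.

(ii) Let $\theta$ be a test cut-off in a chart, and let $w\in D(H_a^0)$. Apply (W) to $\theta u^\ve$ and use Lemma \ref{l:comm}. We find $\theta w\in D(H_a^0)$ and
\begin{equation}\label{comm0}
\|[H_a^0,\theta]w\|\le C\|w\|^{1/2}\|w\|_1^{1/2}.
\end{equation}
If instead $w\in\DD_c$, we apply (W) to $\theta w^\ve$, with $w^\ve$ from (i), and again find $\theta w\in D(H_a^0)$. All the claims follow by a partition of unity.

(iii) The ``if'' part follows from (ii). For the converse set $G:=H_a^0+1$. By Eq. \eqref{comm0} and a dyadic spectral decomposition, $[G,\theta]G^{-2/3}$ is bounded. The commutator is skew-symmetric. By duality and interpolation it maps $D(G^s)$ to $D(G^{s-2/3})$ for $0\le s\le2/3$, negative indices denoting dual spaces. If $w\in\DD$, and $\theta'=1$ near $\supp\theta$, then
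\[
G\theta w=\theta(L+1)w+[G,\theta]\theta'w
\]
in $D(G^{-1})$. Thus $\theta'w\in D(G^s)$ implies $\theta w\in D(G^{s+1/3})$. Three such steps give $\theta w\in D(G)$.
\end{proof}

\begin{Lemma}\label{l:comp}
Let $\ve\to0$ along a sequence, and let $u^\ve\in D_{loc}(H)$. Assume that $u^\ve$ and $H^\ve u^\ve$ are bounded in $L^2$ on each compact subset of $X^0\backslash\{0\}$. Then there is $w\in\DD$ such that, along a subsequence and for all test cut-offs $\theta$,
\[
\|\theta u^\ve-J\theta w\|+\|J^*\theta u^\ve-\theta w\|\to0,\qquad J^*H^\ve\theta u^\ve\wto L\theta w .
\]
\end{Lemma}
\begin{proof}
For $\theta$ supported in a chart, $\theta u^\ve$ is bounded in $D(H_a^\ve)$ by Lemma \ref{l:comm}. By (W) and a diagonal argument, $J^*u^\ve$ converges in $\HH^{out}_{loc}$ along a subsequence. The claims follow from (W), Eq. \eqref{prod} and Lemma \ref{l:D}-(iii).
\end{proof}
In this situation we say that $u^\ve\to w$ \emph{locally}. Then $\|\theta u^\ve\|\to\|\theta w\|$. Since spheres have measure zero, norms and scalar products also converge on every \emph{shell} $\{r_1<r<r_2\}$, $0<r_1<r_2<\infty$.

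\section{Scale invariance}\label{s:4}
The charts are conic and the operators $H_a^0$ are scale invariant. Hence dilations preserve $\DD_c$ and $\DD$, and $LU_\lambda=\lambda^2U_\lambda L$. In particular $L(1\otimes Y)$ is homogeneous of degree $-2$, and $\Lambda$ is well defined.

\begin{Proposition}\label{p:sep}
\begin{itemize}
\item[(i)] $\Lambda$ is self-adjoint, non-negative, and has compact resolvent.
\item[(ii)] The component $w_\nu$ in $\KK_\nu$ of any $w\in\DD$ satisfies $(Lw)_\nu=\tau_\nu w_\nu$.
\item[(iii)] Each $H_P$ is locally compact, and its part in $\HH^{out}$ is a restriction of $L$.
\end{itemize}
\end{Proposition}
\begin{proof}
On each open stratum $L$ is $-\partial_r^2-r^{-1}\partial_r$ plus $r^{-2}$ times an angular differential expression. Hence, by Lemma \ref{l:D}-(iii), for $f\in C_c^\infty(0,\infty)$ and $Y\in D(\Lambda)$ we have $f\otimes Y\in\DD_c$ and
\begin{equation}\label{sep}
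L(f\otimes Y)=(-f''-r^{-1}f')\otimes Y+r^{-2}f\otimes\Lambda Y .
\end{equation}
Taking $f$ real, we see that $\Lambda$ is symmetric.

For $w\in\DD_c$ set $Y_w:=\int w(r)\,dr/r$. Then $1\otimes Y_w=\int w(\lambda\,\cdot)\,d\lambda/\lambda$ belongs to $\DD$ by Fubini's theorem, and $\Lambda Y_w=\int(Lw)(r)\,r\,dr$. Since $\DD_c$ is dense, so is $D(\Lambda)$. If $Y\in D(\Lambda^*)$, then
\[
(1\otimes Y,Lw)=(Y,\Lambda Y_w)=(\Lambda^*Y,Y_w)=(r^{-2}\otimes\Lambda^*Y,w).
\]
Thus $Y\in D(\Lambda)$, and $\Lambda$ is self-adjoint.

For a test cut-off $\theta$ in a chart, the map $Y\mapsto\theta(1\otimes Y)$ is bounded from $D(\Lambda)$ to $D(H_a^0)$ by the closed graph theorem. Therefore it is compact into $\HH^{out}$. Finitely many charts cover the unit sphere, so $\Lambda$ has compact resolvent.

Suppose that $(Y,\Lambda Y)<0$. For $f$ slowly varying in $\log r$, the function $w=f\otimes Y$ has $(w,Lw)<0$. The vectors of Lemma \ref{l:D}-(i) then have negative energy for all small $\ve$. Along a sparse sequence they have disjoint supports in $X$, against stability. This proves (i).

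Claim (ii) follows by testing against $f\otimes Y$ and using Eq. \eqref{sep}. It implies that $H_P$ extends $L|_{\DD_c}$, so its part in $\HH^{out}$ is a restriction of $L$. Finally, each radial operator is locally compact, and $\tau_\nu\ge\nu^2r^{-2}$ for $\nu\ge1$. This proves (iii).
\end{proof}

In particular, if $Lw=0$ then $w_\nu=r^{-\nu}Y+r^\nu Y'$ for $\nu>0$, and $w_0=Y+Y'\log r$.

\section{Zero-energy solutions}\label{s:5}
Set $b_k^\beta(u):=e^{-(1+\beta)k}\|u\|_{A_k}$ and $\|u\|_{(\beta)}:=\sup_kb_k^\beta(u)$.

\begin{Lemma}\label{l:three}
If $|\beta|\notin\Sigma$, there is an integer $T\ge1$ such that, for all $u\in D_{loc}(H)$ and $k\ge2T$,
\begin{equation}\label{three}
b_k^\beta(u)\le\frac12\max_{|l-k|\le T}b_l^\beta(u)+T\max_{|l-k|\le T}b_l^{\beta-2}(Hu).
\end{equation}
\end{Lemma}
\begin{proof}
Suppose that the inequality fails for every $T$, at some $u$ and $k\ge2T$ depending on $T$. Set $\ve=e^{-k}$ and normalize $\|u\|_{A_k}=1$. For $|j|\le T$ we have
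\[
\|u\|_{A_{k+j}}\le2e^{(1+\beta)j},\qquad\|H^\ve u\|_{A_{k+j}}\le T^{-1}e^{(\beta-1)j}.
\]
By Lemma \ref{l:comp} we get a local limit $w\ne0$ with $Lw=0$. Its norm on $\{e^j<r<e^{j+1}\}$ is at most $2e^{(1+\beta)j}$ for all $j\in\mathbb Z$. Since $\beta\ne\pm\nu$, every $w_\nu$ vanishes, a contradiction.
\end{proof}

We record two elementary consequences of an inequality of this form.
\begin{itemize}
\item[(M)] If $H\varphi=0$ and $2T\le k_1\le k_2$, the maximum of $b_k^\beta(\varphi)$ on $[k_1,k_2]$ is at most its maximum on $[k_1-T,k_1)\cup(k_2,k_2+T]$. If $\ord\varphi<\beta$, letting $k_2\to\infty$ gives
\begin{equation}\label{outward}
\sup_{k\ge k_1}b_k^\beta(\varphi)\le\max_{k_1-T\le k<k_1}b_k^\beta(\varphi).
\end{equation}
\item[(I)] If $0\le b_k\le e^{o(k)}$, and $b_k\le\frac12\max_{|l-k|\le T}b_l+Ce^{-\delta k}$ for large $k$, then $b_k$ decays exponentially. To see this, iterate $\lfloor k/2T\rfloor$ times.
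\end{itemize}

From now on $\beta\in(0,1)$ is fixed, and smaller than all the positive exponents.

\begin{Proposition}\label{p:fred}
The space $\NN$ is finite dimensional, and the orders of its elements lie in $(-\Sigma)\cup\{-\infty\}$. For every $u\in D_{loc}(H)$ with $\|u\|_{(\beta)}<\infty$ there is $\varphi\in\NN$ with
\[
\|u-\varphi\|_{(\beta)}\le C\|Hu\|_{(\beta-2)} .
\]
\end{Proposition}
\begin{proof}
If a solution had finite order $s$ with $|s|\notin\Sigma$, then Lemma \ref{l:three} and (I) would show that its order is less than $s$. This proves the claim on the orders. It also shows that $\NN$ consists exactly of the solutions with $\|\varphi\|_{(\beta)}<\infty$. Taking the supremum in Eq. \eqref{three}, we get
\[
\|u\|_{(\beta)}\le C\big(\|Hu\|_{(\beta-2)}+\|u\|_{\{R<e^{2T}\}}\big).
\]
By the local $H^1$ estimate and Rellich's theorem, a sequence with $\|u_n\|_{(\beta)}\le C$ and $\|Hu_n\|_{(\beta-2)}\to0$ has a subsequence converging on $\{R<e^{2T}\}$. This subsequence then converges in $\|\cdot\|_{(\beta)}$ to an element of $\NN$. Hence the unit ball of $\NN$ is compact, and the estimate follows by contradiction.
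\end{proof}

\begin{Proposition}\label{p:match}
Let $\sigma\to0$ slowly enough. Every sequence $\ve\to0$ has a subsequence along which there are bases $\{\varphi_i^\ve\}$ of $\NN$, and fixed linearly independent $w_i\in\HH^0$, such that $u_i:=\chi\varphi_i^\ve$ satisfies $\|u_i\|_1\le C$ and
\[
\mu:=\max_i\big(\|u_i-Jw_i\|+\|J^*u_i-w_i\|\big)\to0 .
\]
The $w_i$ consist of an orthonormal basis of $Z$ and, for each $\nu\in\Sigma\cap[0,1)$, of $n_\nu$ functions $\chi\psi$. Here $\psi=r^{-\nu}Y$ if $\nu>0$, and $\psi=Y+Y'\log r$ if $\nu=0$, with $Y,Y'\in\KK_\nu$.
\end{Proposition}
\begin{proof}
We use the decomposition $\NN=Z\oplus\bigoplus_\nu E_\nu$.

\emph{Molecules.} Let $\varphi^\ve\in Z$ with $\|\varphi^\ve\|_{\{r<1\}}=1$. Choose $\gamma\in(-1,0)$ smaller than every $-\nu$ with $\nu\in\Sigma\cap[0,1)$. By Eq. \eqref{outward} with weight $\gamma$, Lemma \ref{l:comp} applies. Any local limit $\psi$ solves $L\psi=0$, is square integrable near zero, and has norm $O(e^{(1+\gamma)j})$ on $\{e^j<r<e^{j+1}\}$ for $j\ge0$. Square integrability excludes the terms $r^{-\nu}$ with $\nu\ge1$, and the bound excludes all the others. Thus $\varphi^\ve\to0$ locally.

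It follows that there is $\sigma_0\to0$ such that, for $\sigma\ge\sigma_0$, the norm of $\varphi^\ve$ on $\{c\sigma<r<1\}$ tends to zero, uniformly in the choice of $\varphi^\ve$. For $w_i$ in an orthonormal basis of $Z$, define $\varphi_i^\ve$ by $\iota^\ve w_i=\mathbf 1_{\{r<1\}}\varphi_i^\ve$. The set $\{r<c\sigma\}$ lies in the region $\Omega_b$ of the one-cluster partition, so the claims hold for these $i$.

\emph{Resonances.} Choose $-1<\gamma'<-\nu<\gamma''$ such that $-\nu$ is the only point of $\pm\Sigma$ in $[\gamma',\gamma'']$. Fix a norm on $E_\nu$. On its unit sphere, the numbers $b_k^{\gamma'}(\varphi)$ with $k<2T$ are bounded by some $C_1$, while $\sup_kb_k^{\gamma'}(\varphi)=\infty$. By compactness there is $k_0$ with $\max_{k\le k_0}b_k^{\gamma'}(\varphi)>C_1$ on the whole sphere. By (M), for all $k_2\ge k_0$ and $\varphi\in E_\nu$,
\[
\max_{k\le k_2}b_k^{\gamma'}(\varphi)\le\max_{k_2<k\le k_2+T}b_k^{\gamma'}(\varphi).
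\]
We combine this with Eq. \eqref{outward} for the weight $\gamma''$. For a fixed, sufficiently wide shell $\Xi$ and all small $\ve$, we get
\begin{equation}\label{twosided}
\|\varphi\|_{A_k}\le C\max\big\{(\ve e^k)^{1+\gamma'},(\ve e^k)^{1+\gamma''}\big\}\,\|\varphi\|_\Xi,\qquad k\ge0,\ \varphi\in E_\nu .
\end{equation}
Take a basis of $E_\nu$ which is orthonormal on $\Xi$. Along a subsequence it converges locally to solutions of $L\psi=0$, which are orthonormal on $\Xi$ and obey the same bounds. These solutions have the stated form. By Eq. \eqref{twosided} the norms on $\{r<\rho\}$ are $O(\rho^{1+\gamma'})$ for $\ve\le\rho\le1$. Together with the local convergence, this gives $\mu\to0$.

In both cases $\|u_i\|_1\le C$ follows from Lemma \ref{l:comm}.
\end{proof}

\begin{Proposition}\label{p:dec}
Along the same subsequence, every $u\in D(H^\ve)$ with $\|u\|_1\le1$ can be written as
\begin{equation}\label{dec}
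u=\sum_ic_iu_i+v,\qquad|c|+\|v\|_1\le C,\qquad\|v\|_{\{r<\rho\}}\le C\rho^{1+\beta}\quad(\ve\le\rho\le1/2).
\end{equation}
\end{Proposition}
\begin{proof}
By Lemma \ref{l:comm}, $\|H\chi u\|_{(\beta-2)}\le C\ve^{1+\beta}$. Prop. \ref{p:fred} gives $\varphi=\sum c_i\varphi_i^\ve$ with $\|\chi u-\varphi\|_{A_k}\le C(\ve e^k)^{1+\beta}$ for all $k$. Hence $\chi\varphi$ is bounded. Since $J^*\chi\varphi=\sum c_iw_i+O(\mu|c|)$ and the $w_i$ are independent, $c$ is bounded. Set $v=u-\chi\varphi$.
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:step}}\label{s:6}
The statements on $\NN$ in Th. \ref{t:step} are contained in Prop. \ref{p:fred}.

\subsection{Identification of the limit points}
We work along a subsequence as in Prop. \ref{p:match}. By stability, $-C\ve^2\le(H^\ve+1)^{-1}\le1$ for small $\ve$. Passing to a further subsequence, the compression of $J^*(H^\ve+1)^{-1}J$ to $\HH^{out}$ converges weakly to an operator $0\le\widehat R\le1$.

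Let $g\in\HH^{out}$, $u^\ve=(H^\ve+1)^{-1}Jg$ and $w=\widehat Rg$. Pairing $(H^\ve+1)u^\ve=Jg$ with the vectors of Lemma \ref{l:D}-(i), we get $w\in\DD$ and $(L+1)w=g$. Therefore $\widehat R$ is injective, and $\WH:=\widehat R^{-1}-1$ is a non-negative self-adjoint restriction of $L$. Its domain contains $\DD_c$.

Let $w_i=\chi\psi$. The functions $H^\ve u_i$ are supported in $\{1/2\le r\le1\}$. By Lemma \ref{l:comp} and Prop. \ref{p:match} we can pass to the limit in $(H^\ve u_i,u^\ve)=(u_i,H^\ve u^\ve)$, and we obtain $(Lw_i,w)=(w_i,\WH w)$. Hence $w_i\in D(\WH)$.

Set $H^0:=\WH\oplus0$. Apply Prop. \ref{p:dec} to $u^\ve$ and pass to the weak limit. We find that every $w\in D(H^0)$ with $\|w\|_1\le1$ satisfies
\begin{equation}\label{dec0}
w=\sum_ic_i'w_i+v^0,\qquad|c'|+\|v^0\|_1\le C,\qquad\|v^0\|_{\{r<\rho\}}\le C\rho^{1+\beta}\quad(0<\rho\le1/4),
\end{equation}
with $v^0\in\HH^{out}$.

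For $0<\nu<1$ let $P_\nu$ project on the span of the $n_\nu$ vectors $Y$ of Prop. \ref{p:match}. Eq. \eqref{dec0} gives $P_\nu^\perp w^-=0$. Green's formula for $w$ and $\chi r^{-\nu}Y\in D(\WH)$ gives $P_\nu w^+=0$.

For $\nu=0$ we use Kre\u\i n's theorem: the resolvent at $-1$ of any non-negative self-adjoint extension of a densely defined operator lies between those of the Friedrichs and of the Kre\u\i n extensions \cite{AS}. We apply it to $\bigoplus_\nu\tau_\nu|_{C_c^\infty}$. Both extremal extensions are direct sums. They agree for $\nu=0$, because all the other extensions of $\tau_0$ (the planar point interactions) have a negative eigenvalue \cite[Ch. I.5]{AGHH}. Hence $\widehat R$ coincides on that sector with the resolvent of the Friedrichs extension.

We have shown that $H^0\subset H_P$. Both operators are self-adjoint, so $H^0=H_P$.

\subsection{Norm convergence. Proof of Th. \ref{t:step}-(i)}
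Let $C\sigma\le\rho\le1/8$ and $\|u\|_1,\|w\|_1\le1$. We first claim that
\begin{equation}\label{outer}
|\dd(u,w)|\le C\rho^{-p}\eta_*\quad\text{if $u$ or $w$ is supported in $\{r\ge\rho/2\}$},
\end{equation}
and that the same bound holds for $\|(1-JJ^*)u\|$, respectively $\|(1-J^*J)w\|$.

Take a finite admissible partition of unity $\{\theta_j\}$ on $\{r\ge1/8\}$, subordinate to conic charts and vanishing near zero. Take admissible $\theta_j'$ in the same charts, also vanishing near zero, and equal to one on a $c$-neighborhood of $\supp\theta_j$. Rescale all of them by $\rho$. By Eq. \eqref{commrho} they map $D(H^\ve)$ to $D(H_a^\ve)$ with norm at most $C\rho^{-2}$. By (W) the same bound holds from $D(H^0)$ to $D(H_a^0)$, because the elements of $D(\WH)$ were obtained as weak limits. If $u$ is supported in $\{r\ge\rho/8\}$, then locality and the support property of $J$ give
\[
\dd(u,w)=\sum_j\dd_{a_j}(\theta_ju,\theta_j'w),
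\]
where $\dd_a$ is the form $\dd$ of the product system. If only $w$ is supported in $\{r\ge\rho/2\}$, we may first replace $u$ by $(1-\chi_{\rho/4})u$. Now Eq. \eqref{outer} follows from Eq. \eqref{prod}, and so do the other two bounds. Once $H^0$ is fixed, these estimates hold for all small $\ve$.

Next we treat the vectors $u_i$ and $w_i$. Let $\theta$ be a radial test cut-off equal to one near $\{1/2\le r\le1\}$, where $H^\ve u_i$ and $H^0w_i$ are supported. Up to errors $O(\mu+\eta_*)$,
\[
(H^\ve u_i,Jw)=(H^\ve u_i,J\theta w)\approx(u_i,JH^0\theta w)\approx(w_i,H^0\theta w)=(w_i,H^0w)\approx(u_i,JH^0w).
\]
Thus $|\dd(u_i,w)|\le C(\mu+\eta_*)$. Exchanging the two spaces, we get the same bound for $\dd(u,w_i)$.

It remains to consider the remainders $v$ and $v^0$ in Eq.s \eqref{dec} and \eqref{dec0}. By Eq. \eqref{commrho}, $\|H^\ve\chi_\rho v\|\le C\rho^{\beta-1}$. Therefore
\[
|\dd(\chi_\rho v,v^0)|\le\|H^\ve\chi_\rho v\|\,\|v^0\|_{\{r<2\rho\}}+\|\chi_\rho v\|\,\|H^0v^0\|\le C\rho^{2\beta},
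\]
while $\dd((1-\chi_\rho)v,v^0)$ is covered by Eq. \eqref{outer}. The same decompositions bound $(1-JJ^*)u$ and $(1-J^*J)w$, since $\|(1-JJ^*)u_i\|$ and $\|(1-J^*J)w_i\|$ are at most $\mu$. In conclusion,
\begin{equation}\label{final}
\eta(H^\ve,H_P)\le C\big(\mu+\rho^{2\beta}+\rho^{-p}\eta_*\big).
\end{equation}
Letting first $\ve\to0$ and then $\rho\to0$, we obtain Th. \ref{t:step}-(i).

\subsection{Uniqueness and rate. Proof of Th. \ref{t:step}-(ii) and (iii)}
If $n_\nu\in\{0,\dim\KK_\nu\}$ for all $\nu\in(0,1)$, the ranks determine $P$. For (ii) we may thus assume that no proper subsystem is marginal. Take $\sigma=\ve^{1/2}$. By (iii) for the proper subsystems, $\eta_*\le C\ve^\delta$.

The molecules of the proper subsystems have order less than $-1$. They are square integrable, and the maps $\iota^\ve$ differ from the inclusions by $O(\ve^\delta)$. Let $\II:\HH^{out}\to\HH$ be the operator $\sum_b\widehat J_b$ at $\ve=1$, with the inclusions in place of the maps $\iota^\ve$. By Eq. \eqref{hat} and the bounds that accompany Eq. \eqref{outer},
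\begin{equation}\label{cov}
\|J^\ve w-\II U_\ve w\|\le C\rho^{-p}\ve^\delta\|w\|_1\qquad\text{for $w\in\DD_c$ supported in $\{r\ge\rho/2\}$}.
\end{equation}
This allows us to compare different scales.

\begin{Proposition}\label{p:lead}
Assume that no proper subsystem is marginal, and let $0<\nu<1$. For each $\varphi\in E_\nu$ there is $Y(\varphi)\in\KK_\nu$ such that, on every fixed shell,
\begin{equation}\label{lead}
\ve^{1-\nu}\varphi=J^\ve\big(r^{-\nu}Y(\varphi)\big)+O(\ve^\delta).
\end{equation}
The map $\varphi\mapsto Y(\varphi)$ is linear and injective.
\end{Proposition}
\begin{proof}
We first construct approximate solutions. Let $\zeta(r):=\chi(r)-\chi(er)$, so that $\sum_{k\in\mathbb Z}\zeta(e^{-k}r)=1$. For $s=\pm\nu$ and $Y$ in a basis of $\KK_\nu$, set $w=\zeta r^sY\in\DD_c$. Then $r^sY=\sum_ke^{(1+s)k}U_{e^{-k}}w$. With $w^\ve$ from Lemma \ref{l:D}-(i) and $k_0$ large, define
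\[
\Phi_Y^\pm:=\sum_{k\ge k_0}e^{(1+s)k}\,w^{e^{-k}},
\]
and extend this definition linearly in $Y$. On a fixed shell at scale $\ve$, only the terms with $|k+\log\ve|\le C$ contribute. By Eq. \eqref{cov}, in these terms we can replace $J^{e^{-k}}$ by $J^\ve U_{e^{-k}/\ve}$, with an error $O(\ve^\delta)$. This applies both to $w$ and to $Lw\in\DD_c$. Since $L(r^sY)=0$, we get on every fixed shell
\begin{equation}\label{Phi}
\ve^{1\pm\nu}\Phi_Y^\pm=J^\ve(r^{\pm\nu}Y)+O(\ve^\delta),\qquad\ve^{1\pm\nu}H^\ve\Phi_Y^\pm=O(\ve^\delta).
\end{equation}

For $u\in D_{loc}(H)$ define $q_k(u)\in\KK_\nu$ by
\[
(Y',q_k(u)):=-\frac1{2\nu}\big(\Phi_{Y'}^+,[H,\chi(e^{-k}R)]u\big).
\]
A direct computation gives $\int r^\nu[\tau_\nu,\chi]r^{-\nu}\,r\,dr=-2\nu$. Hence, if $\ve=e^{-k}$ and $\ve^{1-\nu}u^\ve\to r^{-\nu}Y$ locally, then $q_k(u^\ve)\to Y$.

It follows that Eq. \eqref{three} remains true for the weight $-\nu$, provided that we add $T|q_k(u)|$ to its right hand side. Indeed, the local limit in the proof of Lemma \ref{l:three} is now of the form $r^{-\nu}Y$, and the additional term forces $Y=0$.

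With $\zeta_k:=\zeta(e^{-k}R)$, the symmetry of $H$ gives
\[
-2\nu\big(Y',q_k(u)-q_{k-1}(u)\big)=(H\Phi_{Y'}^+,\zeta_ku)-(\Phi_{Y'}^+,\zeta_kHu).
\]
By Eq. \eqref{Phi} this is exponentially small in $k$, both for $u=\varphi$ and for $u=\Phi_Y^-$. Thus $q_k(\varphi)$ converges exponentially fast to a vector $Y=Y(\varphi)$, and $q_k(\varphi-\Phi_Y^-)$ decays exponentially. By the modified inequality and (I), $\ord(\varphi-\Phi_Y^-)<-\nu$. Together with Eq. \eqref{Phi}, this gives Eq. \eqref{lead}. If $Y=0$ then $\ord\varphi<-\nu$, so $\varphi=0$.
\end{proof}

By Prop. \ref{p:lead}, the range of $P_\nu$ is $Y(E_\nu)$ along every sequence. By Eq. \eqref{hat}, local limits do not depend on the choice of $\sigma$. This proves (ii).

To prove (iii), assume that $S$ is not marginal either. Then $0\notin\Sigma$. The elements of $Z$ have order at most $-1-\delta$, so their contribution to $\mu$ is $O(\ve^\delta)$ for $\sigma=\ve^{1/2}$. For the resonances we take $\varphi_i^\ve=\ve^{1-\nu}\varphi_i$, where $\{\varphi_i\}$ is a fixed basis of $E_\nu$, and $w_i=\chi\psi_i$ with $\psi_i=r^{-\nu}Y(\varphi_i)$.

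Let $\rho=e^{-j_0}$. For $0\le j<j_0$, multiply Eq. \eqref{lead} at scale $e^j\ve$ by $\zeta$, and rewrite it in terms of $\II$ by means of Eq. \eqref{cov}. Summing over $j$ and using Eq. \eqref{cov} again, we find
\[
\|(\chi-\chi_\rho)\varphi_i^\ve-J(\chi-\chi_\rho)\psi_i\|\le C\rho^{-p}\ve^\delta .
\]
The analogous estimate with $J^*$ follows from the bound on $1-J^*J$ in $\{r\ge\rho/2\}$. By Eq. \eqref{twosided}, the parts in $\{r<\rho\}$ are $O(\rho^{1+\gamma'})$. Hence $\mu\le C(\rho^{\delta}+\rho^{-p}\ve^\delta)$. Taking $\rho$ comparable to a small power of $\ve$ in Eq. \eqref{final}, we obtain (iii). This completes the proofs of Th.s \ref{t:step} and \ref{t:main}.\qed

\subsection{Proof of the corollaries}
\begin{proof}[Proof of Cor. \ref{c:cases}]
(i) Assume inductively that the limits of the proper subsystems are free Laplacians. On a stratum of dimension $k$, the exponents are then among the numbers $k/2-1+l$, $l=0,1,\dots$. Since $k$ is a multiple of $d$, none of them lies in $(0,1)$. So $S$ is not exceptional, and $H_P$ is again the free Laplacian.

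(ii) By (i) we may assume $d\in\{1,3\}$. Two-body systems then have exponents in $\frac12+\mathbb Z$, and are not marginal. Hence an exceptional subsystem has at least four bodies and a solution of order in $(-1,0)$.

(iii) We show by induction that $P$ is unique. Let $H\varphi=0$ and $\ord\varphi<0$. The energy of $\chi(\ve R)\varphi$ is at most $C\ve^2\|\varphi\|^2_{\{1/2<r<1\}}$, which tends to zero. All the terms of $H$ are non-negative, so the same holds for each of them.

In a free system $\varphi$ is therefore constant. This is compatible with $\ord\varphi<0$ only for $\varphi=0$ or for two particles, so the system is not exceptional.

In a pinned system, the Cauchy--Schwarz inequality gives $h_i\varphi=0$ weakly for each $i$. Hence $\varphi$ is affine in each coordinate along the leads. Since $\ord\varphi<0$, it vanishes when two particles are on the leads. When exactly one particle is on a lead, $\varphi$ does not depend on its coordinate, and equals a zero mode of the other particles supported in the core. In particular all molecules are supported in the core. Thus $\ve^{1/2}\varphi=J(r^{-1/2}Y)$ on every fixed shell for small $\ve$, with $Y$ independent of $\ve$. This determines $P$.
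\end{proof}

\begin{proof}[Proof of Cor. \ref{c:trap}]
Denote min-max values by $\lambda_j$. For $\omega=\ve^2$ we have $E_j(\omega)/\omega=\lambda_j(H^\ve+r^2)$. Take a subsequence as in Th. \ref{t:step}-(i), and set $F_K:=\min\{r^2,K\}$.

Since $F_K$ is bounded and Lipschitz, $\eta(H^\ve+F_K,H_P+F_K)\to0$. With $G=(H_P+F_K+1)^{-1}$, the resolvent $(H^\ve+F_K+1)^{-1}$ is $JGJ^*+o(1)$. The operator $JGJ^*$ has the same max-min values as $G^{1/2}J^*JG^{1/2}=G+o(1)$. Hence $\lambda_j(H^\ve+F_K)\to\lambda_j(H_P+F_K)$. The IMS localization formula gives, uniformly in $\ve$,
\[
\min\{\lambda_j(H^\ve+r^2),K/4\}-C/K\le\lambda_j(H^\ve+F_K)\le\lambda_j(H^\ve+r^2).
\]
By monotone convergence and local compactness, $\lambda_j(H_P+F_K)\to\lambda_j(H_P+r^2)$ as $K\to\infty$. Therefore $\lambda_j(H^\ve+r^2)\to\lambda_j(H_P+r^2)$.

The radial oscillator $\tau_\nu+r^2$, with behavior $r^{\pm\nu}$ at zero, has eigenvalues $2(1\pm\nu)+4l$. So the spectrum of $H_P+r^2$ is the one in the statement. It depends only on the ranks $n_\nu$, and hence not on the subsequence.
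\end{proof}

\appendix
\section{Proof of the commutator estimate}\label{a:A}
We prove Lemma \ref{l:comm}. Derivatives are taken with respect to $\ve x$. Let $\mathfrak h$ be the quadratic form of $H^\ve$, without the symmetry constraint. For a real Lipschitz function $f$ on $X^0$, the IMS formula reads
\begin{equation}\label{ims}
\mathfrak h[fu]=\operatorname{Re}(f^2u,H^\ve u)+\||\nabla f|u\|^2 .
\end{equation}
Integration by parts gives $[H^\ve,\theta]u=-2\sum_i\xi_i\cdot\nabla_iu-(\Delta\theta)u$. There are no vertex terms, because $\xi_i=0$ when $x_i$ is in the core. The full gradient of $u$ can be of order $\ve^{-1}$. We show that only the total momenta of isolated groups of particles enter the sum.

Fix a configuration in $X^0$ and take a minimal spanning tree on the positions of the bodies. Root it at the core in the pinned case, and anywhere in the free case. For an edge from $i$ to its child $j$, let $Q$ consist of $j$ and its descendants, and set $\nabla_Q:=\sum_{l\in Q}\nabla_l$. Since $\xi_0=0$ in the pinned case, and $\sum_l\nabla_lu=0$ in the free case,
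\[
\sum_i\xi_i\cdot\nabla_iu=\sum_{\text{edges}}(\xi_j-\xi_i)\cdot\nabla_Qu .
\]
By minimality, the length of the edge equals the distance $d_Q$ between $Q$ and the remaining bodies. On a star-graph no edge of the tree joins interior points of different leads; hence, if $d_Q>0$, the group $Q$ lies on one lead. Admissibility gives $|\xi_j-\xi_i|\le C\min\{1,d_Q\}$.

Let $f$ be a symmetric Lipschitz cut-off, supported in $O$ and equal to one on $\supp\nabla\theta$. Let $c_0$ exceed the ranges of all the potentials. Set $f_Q:=f\min\{1,(d_Q-c_0\ve)_+\}$, with $f_Q:=0$ where $Q$ is spread over several leads. The functions $f_Q$ are uniformly Lipschitz, and pointwise
\[
\Big|\sum_i\xi_i\cdot\nabla_iu\Big|\le C\sum_Qf_Q|\nabla_Qu|+C\ve f|\nabla u| .
\]

On $\supp f_Q$ the group $Q$ does not interact with the remaining bodies. There $H^\ve$ is the sum of the Hamiltonians of two proper subsystems (or single bodies) and of a positive multiple of $-\nabla_Q^2$. The function $f_Qu$ has the prescribed symmetry in each of the two groups, so both subsystem terms are non-negative. By Eq. \eqref{ims},
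\[
\|\nabla_Q(f_Qu)\|^2\le C\,\mathfrak h[f_Qu]\le C\|u\|_O\big(\|u\|_O+\|H^\ve u\|_O\big).
\]
Finally, the form of $H$ is coercive in $H^1$ up to a multiple of the $L^2$-norm. Therefore $\ve^2\|\nabla(fu)\|^2\le C(\ve^2|\mathfrak h[fu]|+\|fu\|^2)$, which obeys the same bound. The lemma follows.\qed

\begin{thebibliography}{99}
\bibitem{AGHH} Albeverio, S., Gesztesy, F., H{\o}egh-Krohn, R., and Holden, H., \emph{Solvable models in quantum mechanics}, 2nd ed., AMS Chelsea, 2005.
\bibitem{AS} Alonso, A. and Simon, B., \emph{The Birman--Kre\u\i n--Vishik theory of self-adjoint extensions of semibounded operators}, J. Operator Theory \textbf{4} (1980), 251--270.
\bibitem{BBV} Barth, S., Bitter, A., and Vugalter, S., \emph{Decay properties of zero-energy resonances of multi-particle Schr\"odinger operators and why the Efimov effect does not exist for systems of $N\ge4$ particles}, arXiv:1910.04139.
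\bibitem{BCFT} Basti, G., Cacciapuoti, C., Finco, D., and Teta, A., \emph{The three-body problem in dimension one: from short-range to contact interactions}, J. Math. Phys. \textbf{59} (2018), 072104.
\bibitem{BBKR} Berkolaiko, G., Borisov, D., King, M., and Royer, J., \emph{Two escape rates for negative eigenvalues of quantum graphs with a shrinking core}, arXiv:2608.08946.
\bibitem{BLS} Berkolaiko, G., Latushkin, Y., and Sukhtaiev, S., \emph{Limits of quantum graph operators with shrinking edges}, Adv. Math. \textbf{352} (2019), 632--669.
\bibitem{BK} Bolte, J. and Kerner, J., \emph{Quantum graphs with singular two-particle interactions}, J. Phys. A \textbf{46} (2013), 045206.
\bibitem{Bor} Borisov, D.~I., \emph{Analyticity of resolvents of elliptic operators on quantum graphs with small edges}, Adv. Math. \textbf{397} (2022), 108125.
\bibitem{C} Cacciapuoti, C., \emph{Scale invariant effective Hamiltonians for a graph with a small compact core}, Symmetry \textbf{11} (2019), 359.
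\bibitem{CDFMT} Correggi, M., Dell'Antonio, G., Finco, D., Michelangeli, A., and Teta, A., \emph{A class of Hamiltonians for a three-particle fermionic system at unitarity}, Math. Phys. Anal. Geom. \textbf{18} (2015), 32.
\bibitem{GoH} Golovaty, Yu.~D. and Hryniv, R.~O., \emph{On norm resolvent convergence of Schr\"odinger operators with $\delta'$-like potentials}, J. Phys. A \textbf{43} (2010), 155204.
\bibitem{Gri} Gridnev, D.~K., \emph{Why there is no Efimov effect for four bosons and related results on the finiteness of the discrete spectrum}, J. Math. Phys. \textbf{54} (2013), 042105.
\bibitem{GH} Griesemer, M. and Hofacker, M., \emph{From short-range to contact interactions in two-dimensional many-body quantum systems}, arXiv:2103.06834.
\bibitem{GHL} Griesemer, M., Hofacker, M., and Linden, U., \emph{From short-range to contact interactions in the 1d Bose gas}, arXiv:1908.05705.
\bibitem{LM} Lockhart, R.~B. and McOwen, R.~C., \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{12} (1985), 409--447.
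\bibitem{MS} Moser, T. and Seiringer, R., \emph{Stability of a fermionic $N+1$ particle system with point interactions}, Comm. Math. Phys. \textbf{356} (2017), 329--355.
\bibitem{NS} Nishida, Y. and Son, D.~T., \emph{Nonrelativistic conformal field theories}, Phys. Rev. D \textbf{76} (2007), 086004.
\bibitem{Post} Post, O., \emph{Spectral analysis on graph-like spaces}, Lecture Notes in Math., vol. 2039, Springer, 2012.
\bibitem{Sim} Simon, L., \emph{Isolated singularities of extrema of geometric variational problems}, Lecture Notes in Math., vol. 1161, Springer, 1985, pp. 206--277.
\bibitem{SW} Skibsted, E. and Wang, X.~P., \emph{Spectral analysis of $N$-body Schr\"odinger operators at two-cluster thresholds}, arXiv:2304.11904.
\bibitem{Sob} Sobolev, A.~V., \emph{The Efimov effect. Discrete spectrum asymptotics}, Comm. Math. Phys. \textbf{156} (1993), 101--126.
\bibitem{WC} Werner, F. and Castin, Y., \emph{Unitary gas in an isotropic harmonic trap: symmetry properties and applications}, Phys. Rev. A \textbf{74} (2006), 053604.
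\end{thebibliography}

\end{document}
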